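\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathsf T}
\newcommand{\MM}{\mathfrak M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cc}{\mathsf c}
\newcommand{\uu}{\mathsf u}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\fin}{f_{\rm in}}

\title[Implosion for the polyatomic Boltzmann equation]{Finite time implosion for the Boltzmann equation of polyatomic gases in three dimensions}
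\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the inhomogeneous Boltzmann equation in $\R^3$ whose mass density and temperature become infinite in finite time. The gas is polyatomic and its collision rate is $|v-v_*|^\gamma$, for any $\gamma\in[0,1]$, from Maxwell molecules to hard spheres. The mean number of internal degrees of freedom has to exceed an explicit threshold, equal to $2\sqrt2$ for hard spheres, and to avoid a discrete set. For mixtures, the second restriction is met by adjusting the initial data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Boltzmann equation describes a dilute gas through the distribution of the states of its molecules. One of the central questions of kinetic theory is whether its smooth solutions can break down in finite time. We show that they can, in three dimensions and with physical collision rates, when the molecules have enough internal degrees of freedom.

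We consider a gas of $N\ge1$ species of molecules with unit mass. A molecule of species $i$ has $\delta_i\ge2$ internal degrees of freedom. The rotations of a linear molecule give $\delta_i=2$, and those of a nonlinear one give $\delta_i=3$. The state of a molecule is $\xi=(i,v,I)$, where $v\in\R^3$ is its velocity and $I>0$ is its internal energy. We write
\[
\ell_i=3+\delta_i,\qquad e(\xi)=\tfrac12|v|^2+I,\qquad \dd\xi=I^{\delta_i/2-1}\dd I\dd v,
\]
and integrals in $\xi$ include the sum over $i$. The equation is
\begin{equation}\label{e:boltzmann}
\partial_tf+v\cdot\nabla_xf=Q(f,f)\qquad\text{for } t>0,\ x\in\R^3,
\end{equation}
with the collision operator
\begin{equation}\label{e:Q}
Q(f,g)(\xi)=\iint\big(f(\xi')g(\xi'_*)-f(\xi)g(\xi_*)\big)\,|v-v_*|^\gamma\dd P(\xi',\xi'_*)\dd\xi_*,\qquad\gamma\in[0,1].
\end{equation}
A collision preserves the two species and the quantities $v_c=\frac12(v+v_*)$ and $E=\frac14|v-v_*|^2+I+I_*$. The probability measure $P$ is the law of
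\[
v'=v_c+\sqrt{\varrho_1E}\,\omega,\quad v'_*=v_c-\sqrt{\varrho_1E}\,\omega,\quad I'=\varrho_2(1-\varrho_1)E,\quad I'_*=(1-\varrho_2)(1-\varrho_1)E.
\]
Here $\omega$, $\varrho_1$, $\varrho_2$ are independent, $\omega$ is uniform on $S^2$, $\varrho_1$ has the Beta law with parameters $(\frac{3+\gamma}2,\frac{\delta_i+\delta_{i_*}}2)$, and $\varrho_2$ has the Beta law with parameters $(\frac{\delta_i}2,\frac{\delta_{i_*}}2)$. This is the Borgnakke--Larsen model with variable hard sphere cross section \cite{BL,BDLP,Bird}. It conserves mass, momentum and energy, and it satisfies the $H$-theorem. For $\gamma=1$ the molecules collide at the rate of hard spheres.

The hydrodynamic quantities are the mass density $\rho_i$ of each species, the total density $\rho=\sum\rho_i$, and the velocity $u$ and temperature $\theta$ given by
\[
\rho u=\int vf\dd\xi,\qquad \tfrac12\rho|u|^2+\tfrac12\theta\sum_i\ell_i\rho_i=\int ef\dd\xi .
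\]
The Maxwellian with these parameters is
\[
M(\xi)=\frac{\rho_i}{(2\pi)^{3/2}\,\Gamma(\delta_i/2)\,\theta^{\ell_i/2}}\exp\Big(-\frac{\frac12|v-u|^2+I}{\theta}\Big).
\]

For the monatomic equation without cut-off, Imbert and Silvestre \cite{IS} proved that solutions stay smooth as long as their hydrodynamic quantities stay under control. They asked, in effect, whether this control can be lost, and they regarded an implosion like those of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} as a likely scenario. Kinetic implosions have since been constructed for collision rates $|v-v_*|^\gamma$ with $\gamma>\sqrt3$ \cite{BCGJVY,JSWZZ,NC}. These rates are well above that of hard spheres, the largest one produced by the usual molecular interactions. Golding, Henderson and Silvestre \cite{GHS} showed that the known smooth Euler implosions cannot produce a singularity of a monatomic gas when $\gamma<\sqrt3$.

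Our main result is that implosions do occur in the physical range $\gamma\in[0,1]$ for polyatomic gases.

\begin{thm}[Finite time implosion]\label{t:main}
There is a set $\Sigma\subset(3,\infty)$, with no accumulation point in $(3,\infty)$, for which the following holds. Let $\gamma\in[0,1]$ and let $\mu_1,\dots,\mu_N>0$ have sum one. Assume that $\ell:=3+\sum_i\mu_i\delta_i$ satisfies
\begin{equation}\label{e:threshold}
(\sqrt\ell-1)^2>4-2\gamma\qquad\text{and}\qquad\ell\notin\Sigma .
\end{equation}
Then there are $r>1$ and smooth profiles $\cc:\R^3\to(0,\infty)$, $\uu:\R^3\to\R^3$ with the following property. For every small $\eps>0$, there is a positive local Maxwellian $\fin$, whose parameters are $C^\infty$ in $x$ and constant for $|x|\geq2$, such that the classical solution of \eqref{e:boltzmann} starting from $\fin$ exists on $[0,T)$, with $T=\eps$, and implodes at time $T$. More precisely, as $\tau=T-t\to0$,
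\[
\tau^{\ell(1-\frac1r)}\rho_i\to\frac{\mu_i}{\eps}\,\cc(y)^\ell,\qquad
\tau^{1-\frac1r}u\to\uu(y),\qquad
\tau^{2-\frac2r}\theta\to\frac{\ell}{\ell+2}\,\cc(y)^2,\qquad
\frac1\rho\int|f-M|\dd\xi\to0,
\]
locally uniformly in $y$. All quantities are evaluated at $(t,\tau^{1/r}y)$, and $M$ is the Maxwellian of $f$.
\end{thm}

Classical solutions are defined in Definition~\ref{d:solution}. They are unique, nonnegative and $C^\infty$ in $x$, and they decay faster than any power of $e(\xi)$.

\begin{remark}
Condition \eqref{e:threshold} has a simple meaning. In an isentropic implosion $\rho\approx\theta^{\ell/2}$, so internal degrees of freedom let the gas become denser for a given temperature. The inequality says that, in the fastest implosions of \cite{MRRS1}, the mean free path shrinks faster than the imploding region. For $\ell=3$ it would read $\gamma>\sqrt3$, which is the monatomic threshold.
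\end{remark}

\subsection{Consequences of the main theorem}

Let $\delta_*(\gamma)=2-2\gamma+2\sqrt{4-2\gamma}$, so that $\delta_*(1)=2\sqrt2$ and $\delta_*(0)=6$. The inequality in \eqref{e:threshold} is equivalent to $\sum\mu_i\delta_i>\delta_*(\gamma)$.

\begin{cor}\label{c:main}
Equation \eqref{e:boltzmann} has classical solutions that blow up in finite time in each of the following cases.
\begin{enumerate}
\item There is one species, and $\delta_1>\delta_*(\gamma)$ lies outside a discrete set.
\item The $\delta_i$ are not all equal, and $\max_i\delta_i>\delta_*(\gamma)$.
\end{enumerate}
\end{cor}

Indeed, in the second case the $\mu_i$ belong to the data and not to the equation, and we can choose them so that $\ell\notin\Sigma$. No parameter is excluded there. For example, \emph{the Boltzmann equation for a mixture of linear and nonlinear molecules ($\delta_1=2$, $\delta_2=3$) colliding at the hard sphere rate in $\R^3$ is not globally regular}. For such a gas, pointwise bounds on the mass and energy densities, like those assumed in \cite{IS}, cannot be deduced from the smoothness of the data.

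\subsection{Future directions and open problems}

We do not settle the monatomic problem with $\gamma\le1$, with or without cut-off. By \cite{GHS}, a singularity there would need a different mechanism. The set $\Sigma$ comes from the Euler profiles of \cite{MRRS1} and may be empty. We do not prove that a prescribed value, such as $\ell=6$, lies outside of it. Finally, our data are spherically symmetric and are selected by adjusting finitely many parameters. We make no claim about generic data.

\subsection{Previous results}

Smooth self-similar implosions for the Euler equations were found in \cite{MRRS1}. Further profiles, including monatomic ones, are in \cite{BCG,SWWZ}. The first kinetic implosion is due to Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY}, for the Landau equation with $\gamma\in(\sqrt3,2]$. The Boltzmann equation with very hard potentials is treated by Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} with cut-off, and in \cite{NC} without it. These three papers are the closest to ours. The plan of perturbing the local Maxwellian of an Euler implosion, at a fixed small Knudsen number and up to the singular time, comes from \cite{BCGJVY}. In the opposite direction, Zhu \cite{Zhu} proved that monatomic hard spheres do not blow up in one space dimension.

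For polyatomic gases, the homogeneous equation is studied in \cite{GP}, the linearized operator in \cite{Bernhoff}, and small perturbations of equilibrium in \cite{DL}. These papers use various kernels, so we prove all the collision estimates that we need.

\subsection{Strategy of proof}

We write $f=M+G$, where $M$ is the Maxwellian of $f$, as in \cite{LYY}. The proof combines the following ingredients.
\begin{itemize}
\item The Euler profiles of \cite{MRRS1}, recalled in Theorem~\ref{t:profile}. Apart from textbook results, this is the only thing that we use without proof.
\item Collision estimates in $L^2$ with the weight $1/(M+\eta m)$, where $m$ decays polynomially and $\eta$ is small (Section~\ref{s:prelim}). This norm merges the two parts of the decomposition of Caflisch \cite{Caflisch}; see also \cite{GMM}.
\item A continuation criterion (Section~\ref{s:local}). It rests on the classical absorption of the gain term by the loss term in polynomial weights, which is also used in \cite{Zhu}.
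\item A choice of $\eta$, and of one decay exponent for each order of differentiation, that makes the total weight of very fast molecules almost independent of $x$ (Section~\ref{s:cov}). These molecules cross the imploding region without colliding when $\gamma<1$. Our choice makes them harmless.
\item An energy estimate without loss of derivatives (Section~\ref{s:energy}). As in \cite{CCSV}, a weight provides damping outside the sonic cone.
\item A topological argument that removes finitely many unstable Euler modes, in the spirit of \cite{MRRS2} (Section~\ref{s:proof}).
\end{itemize}

\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ when $a\lesssim b\lesssim a$. Constants may depend on the gas, the profile and the parameters fixed so far. They never depend on $\eps$, $t$ or $x$. We set
\[
\T=\partial_t+v\cdot\nabla_x,\qquad\jap\xi=(1+e(\xi))^{1/2},\qquad\jap v=(1+|v|^2)^{1/2},\qquad\nu=\jap v^\gamma .
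\]
The symbol $\partial^\alpha$ denotes a derivative in $x$. Sums over $|\alpha|=j$ run over ordered $j$-tuples, so that they are rotation invariant. Repeated indices $l,m\in\{1,2,3\}$ are summed. Suprema in $\xi$ are essential suprema.

\section{Preliminary estimates for the collision operator}\label{s:prelim}

The measure $P$ is the conditional law of $|v'-v'_*|^\gamma\dd\xi'\dd\xi'_*$ given the two species, $v_c$ and $E$. Hence $\dd\Gamma=|v-v_*|^\gamma\dd P\dd\xi\dd\xi_*$ is invariant when we exchange the two molecules, and when we exchange $(\xi,\xi_*)$ with $(\xi',\xi'_*)$. This gives
\begin{equation}\label{e:weak}
\int Q(f,g)\psi\dd\xi=\int fg_*(\psi'-\psi)\dd\Gamma .
\end{equation}
We denote by $\varphi$ the vector of the $N+4$ collision invariants: the indicator functions of the species, $v$ and $e$. A function $G$ is \emph{microscopic} if $\int G\varphi\dd\xi=0$.

Under $P$, the state $\xi'$ has species $i$ and density
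\begin{equation}\label{e:density}
\mathsf p(\xi'|\xi,\xi_*)=c\,|v'-v_c|^\gamma\,\big(E-|v'-v_c|^2-I'\big)_+^{\delta_{i_*}/2-1}E^{-(1+\gamma+\delta_i+\delta_{i_*})/2}\le CE^{-\ell_i/2}.
\end{equation}
Here we used $\delta_{i_*}\geq 2$. For a function $\Phi(\xi,\xi_*)$, let
\[
Q^+[\Phi](\xi')=\iint|v-v_*|^\gamma\,\Phi\,\mathsf p\dd\xi\dd\xi_* .
\]
Then $Q(f,g)=Q^+(f,g)-f\nu[g]$, with $Q^+(f,g)=Q^+[fg_*]$ and $\nu[g]=\int|v-v_*|^\gamma g_*\dd\xi_*$.

\subsection{The gain term}

Let $\ell_+=\max\ell_i$ and $p_0=2\ell_++4$. For $p\ge p_0$ we define
\[
m_p=\nu^{-1}\jap\xi^{-p-\ell_i},\qquad|f|_p=\sup_\xi\frac{|f|}{m_p},\qquad[g]_1=\int\nu|g|\dd\xi,\qquad[g]_2=\|\jap\xi^{p_0}g\|_{L^2(\dd\xi)} .
\]
We have $\int\nu\jap\xi^{\ell_++1}|g|\dd\xi\lesssim[g]_2\lesssim|g|_{p_0}$. We will also use
\begin{equation}\label{e:nu}
|v-v_*|^\gamma\le\nu\nu_*,\qquad\nu\lesssim\jap\xi,\qquad\nu[g]\ge\nu\int g\dd\xi-[g]_1\quad\text{for }g\ge0 .
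\end{equation}

\begin{lemma}[Bound for the gain term]\label{l:gain}
There are constants $C_0$, independent of $p$, and $C_p$ for which the following holds. Let
\[
\mathcal G_p(f,g)=|f|_p\Big(\frac{C_0}p[g]_1+\frac{C_p}{\jap\xi}[g]_2\Big)\nu m_p .
\]
If $|\Phi|\le|f_1(\xi)g_1(\xi_*)|$ and $|\Phi|\le|g_2(\xi)f_2(\xi_*)|$, then for all $p,p'\ge p_0$,
\[
|Q^+[\Phi]|\le\mathcal G_p(f_1,g_1)+\mathcal G_{p'}(f_2,g_2).
\]
In particular $|Q^+(f,g)|\le\mathcal G_p(f,g)+\mathcal G_{p'}(g,f)$.
\end{lemma}

\begin{proof}
We evaluate at a state $\xi'$, with energy $e'$ and with $\ell'=\ell_{i'}$. The integrand vanishes unless $e+e_*\ge e'$. On the set $\{E\le1\}\cup\{e\ge e_*\}$ we use the first bound for $\Phi$, and we normalize $|f_1|_p=1$. There are three regions.

Where $E\le1$, the three velocities are within distance $2$ of each other and $I,I_*,I'\le1$. The measure $\dd\xi$ is homogeneous of degree $\ell'$, so the integral of $E^{-\ell'/2}$ in $\xi$ is at most $C(1+|\log I_*|)$. By the Cauchy--Schwarz inequality in $\xi_*$, this region contributes at most $C_pm_p(\xi')\jap{\xi'}^{-p_0}[g_1]_2$.

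Where $E>1$ and $e\ge e_*>e'/p$, we have $\mathsf p\le C$ and $e\ge e'/2$. For every $a\geq0$,
\begin{equation}\label{e:tail}
\int_{e\ge a}\nu m_p\dd\xi\le C\int_a^\infty(1+e)^{-p/2-1}\dd e\le\frac Cp(1+a)^{-p/2}.
\end{equation}
Thus, this region contributes at most $C_p\jap{\xi'}^{-p}\jap{\xi'}^{-\ell_+-1}[g_1]_2$.

Where $E>1$ and $e_*\le e'/p$, we have $e\ge(1-1/p)e'$ and $e_*\le e/4$. Since $e\le4E+2e_*$, we get $e\le8E$, and then $\mathsf p\le C\jap{\xi'}^{-\ell'}$. We apply \eqref{e:tail} and use $(1-1/p)^{-p/2}\le2$. The contribution is at most $C_0p^{-1}\jap{\xi'}^{-p-\ell'}[g_1]_1$.

These terms add up to at most $\mathcal G_p(f_1,g_1)$. On the remaining set $\{E>1,\ e_*>e\}$, we use the second bound for $\Phi$ and repeat the last two computations with the molecules exchanged. They only used $\mathsf p\le CE^{-\ell'/2}$.
\end{proof}

\subsection{The spectral gap}

In the rest of this section, $M$ belongs to a family $\mathcal K$ of Maxwellians whose parameters range over a compact subset of $(0,\infty)^N\times\R^3\times(0,\infty)$. Constants are uniform on $\mathcal K$. In particular $\nu[M]\approx\nu$. Let $L_MG=Q(M,G)+Q(G,M)$.

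\begin{lemma}[Spectral gap]\label{l:gap}
Let $\psi\in L^2(\nu M)$ and let $\psi_0$ be its orthogonal projection in $L^2(M)$ onto the collision invariants. Then
\[
\mathcal I(\psi):=-\int\psi\,L_M(M\psi)\dd\xi\gtrsim\int\nu M|\psi-\psi_0|^2\dd\xi .
\]
\end{lemma}

\begin{proof}
The right hand side is comparable to the squared distance from $\psi$ to the invariants in $L^2(\nu M)$. By \eqref{e:weak}, $\mathcal I(\psi)=\frac14\int MM_*(\psi'+\psi'_*-\psi-\psi_*)^2\dd\Gamma$. We can reduce to $u=0$ and $\theta=1$ by translation and scaling, and a change of the $\rho_i$ alters both sides by bounded factors. So it suffices to consider a single $M$.

Let $\dd\pi=|v-v_*|^\gamma MM_*\dd\xi\dd\xi_*$, and let $\mathsf P$ be the conditional expectation for $\pi$ given the species, $v_c$ and $E$. Then
\begin{equation}\label{e:dirichlet}
\mathcal I(\psi)=\int\nu[M]M\psi^2\dd\xi+\int\psi\psi_*\dd\pi-\frac12\|\mathsf P(\psi+\psi_*)\|^2_{L^2(\pi)}.
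\end{equation}
The second term is given by a Hilbert--Schmidt operator on $L^2(\nu M)$, by \eqref{e:nu}.

We claim that $\psi\mapsto\mathsf P\psi$ is compact from $L^2(\nu M)$ to $L^2(\pi)$. The norm of $\psi\mapsto\mathsf P(\psi\one_{e_*>a})$ tends to zero as $a\to\infty$, by Jensen's inequality. We fix $a$ and split $\mathsf P(\psi\one_{e_*\le a})$ according to the size of $E$. On $\{E>b\}$, \eqref{e:density} gives $\mathsf P(\one_{e_*\le a})\le C_ab^{-5/2}$, so this part has small norm for $b$ large, by the Cauchy--Schwarz inequality. The part on $\{E<1/b\}$ has small norm because $\int_{E<1/b}|v-v_*|^\gamma M_*\dd\xi_*\to0$ uniformly in $\xi$. The remaining part is an integral operator with a bounded kernel of bounded support. The claim follows.

If $\mathcal I(\psi)=0$, then $\psi+\psi_*$ depends only on the species, $v+v_*$ and $e+e_*$. We use $(v,e)$ as variables and differentiate in the sense of distributions. The gradient of $\psi$ at $\xi$ equals its gradient at $\xi_*$, so it is a constant independent of the species. Thus $\psi$ is a collision invariant.

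Suppose now that $\psi_n$ are unit vectors of $L^2(\nu M)$, orthogonal to the invariants, with $\mathcal I(\psi_n)\to0$. Any weak limit is an invariant, so $\psi_n\rightharpoonup0$. The last two terms in \eqref{e:dirichlet} tend to zero and the first one is bounded below. This is a contradiction.
\end{proof}

\subsection{A Gaussian weight with a polynomial tail}

For $0<\eta\le1/2$ and $p\ge2p_0$, we define
\[
\MM_p=M+\eta m_p,\qquad\|G\|_p^2=\int\frac{G^2}{\MM_p}\dd\xi,\qquad\|G\|_{p,\nu}^2=\int\frac{\nu G^2}{\MM_p}\dd\xi .
\]
These norms increase with $p$, and $\int\jap\xi^3|G|\dd\xi+[G]_2\lesssim\|G\|_p$. In this subsection, constants may depend on $p$ but not on $\eta$. For every $n\geq0$,
\begin{equation}\label{e:elementary}
\jap\xi^nM\lesssim|\log\eta|^{n/2}\MM_p,\qquad
\|G\|_{p,\nu}\lesssim|\log\eta|\,\|G\|_{p+1},\qquad
\int\jap\xi^nM\frac{\eta m_p}{\MM_p}\dd\xi\lesssim\sqrt\eta .
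\end{equation}
The first inequality is clear where $\jap\xi^2\le C|\log\eta|$. Elsewhere, $M^{1/2}\le\eta$ and $\jap\xi^nM^{1/2}\lesssim m_p$. The second one follows from the first and from $\nu m_{p+1}\lesssim m_p$. The third one follows from $\MM_p\ge2\sqrt{M\eta m_p}$.

\begin{lemma}[Bilinear estimate]\label{l:bilinear}
For $2p_0\le p'\le p$,
\[
\Big|\int\frac{Q(G_1,G_2)\,G_3}{\MM_p}\dd\xi\Big|\lesssim\big(\|G_1\|_{p,\nu}\|G_2\|_{p',\nu}+\|G_1\|_{p',\nu}\|G_2\|_{p,\nu}\big)\|G_3\|_{p,\nu}.
\]
\end{lemma}

\begin{proof}
Let $\psi=G_3/\MM_p$ and $\Phi=\min\big(\MM_p(\xi)\MM_{p'}(\xi_*),\MM_{p'}(\xi)\MM_p(\xi_*)\big)$. By \eqref{e:weak}, the left hand side is at most
\[
\Big(\iint\nu\nu_*\frac{G_1(\xi)^2G_2(\xi_*)^2}\Phi\dd\xi\dd\xi_*\Big)^{1/2}\Big(2\int\Phi\,(\psi'^2+\psi^2)\dd\Gamma\Big)^{1/2}.
\]
The first factor is bounded by the parenthesis in the statement. Clearly $\int\Phi\psi^2\dd\Gamma\lesssim\|G_3\|^2_{p,\nu}$. Since $M\lesssim m_p\le m_{p'}$, we have
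\[
\Phi\le MM_*+C\eta\min\big(m_p(\xi)m_{p'}(\xi_*),m_{p'}(\xi)m_p(\xi_*)\big).
\]
Lemma~\ref{l:gain} gives $Q^+[\Phi]\le M\nu[M]+C\eta\,\mathcal G_p(m_p,m_{p'})\lesssim\nu\MM_p$. Therefore $\int\Phi\psi'^2\dd\Gamma=\int Q^+[\Phi]\psi^2\dd\xi\lesssim\|G_3\|^2_{p,\nu}$.
\end{proof}

\begin{lemma}[Coercivity]\label{l:coercivity}
There is $q\ge2p_0+1$, depending on $\mathcal K$, for which the following holds. If $p\ge q$, $\eta$ is small enough in terms of $p$, and $G$ is microscopic, then
\[
-\int\frac{G\,L_MG}{\MM_p}\dd\xi\gtrsim\|G\|_{p,\nu}^2 .
\]
\end{lemma}

\begin{proof}
Let $\psi=G/\MM_p$ and $m=m_p$, so that $G=M\psi+\eta m\psi$. Since $G$ is microscopic, $\int M\psi\varphi=-\eta\int m\psi\varphi$. Hence $\int\nu M\psi_0^2\lesssim\eta\|G\|_p^2$, and Lemma~\ref{l:gap} gives
\begin{equation}\label{e:coer1}
-\int\psi L_M(M\psi)\dd\xi\ge c\int\nu M\psi^2\dd\xi-C\eta\|G\|_p^2 .
\end{equation}
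Next, $\int\psi L_M(m\psi)\dd\xi=\int m\psi M_*(\psi'+\psi'_*-\psi-\psi_*)\dd\Gamma$. We use $|\psi\psi'|\le\frac18\psi^2+2\psi'^2$, and the same inequality for $\psi'_*$. The last term is at most $\int\nu m|\psi|\int\nu M|\psi|$ in absolute value. We get
\[
\int\psi L_M(m\psi)\dd\xi\le-\frac12\int\nu[M]m\psi^2\dd\xi+2\int\big(Q^+(m,M)+Q^+(M,m)\big)\psi^2\dd\xi+C\int\nu M\psi^2\dd\xi .
\]
By Lemma~\ref{l:gain} with exponents $p$ and $p+1$,
\[
Q^+(m,M)+Q^+(M,m)\le\Big(\frac{2C_0}p[M]_1+\frac{C_p}{\jap\xi}\Big)\nu m .
\]
If $q$ is large, this is at most $\frac18\nu[M]m$ outside a bounded set. On that set it is at most $C\nu M$. Thus
\[
-\int\psi L_M(m\psi)\dd\xi\ge c\int\nu m\psi^2\dd\xi-C\int\nu M\psi^2\dd\xi .
\]
We multiply by $\eta$, add \eqref{e:coer1}, and take $\eta$ small.
\end{proof}

\section{Classical solutions and a continuation criterion}\label{s:local}

\begin{defn}\label{d:solution}
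A \emph{classical solution} is a function $f\ge0$, of class $C^1$ in $t$ and $C^\infty$ in $x$, that solves the equation and has the following properties on every compact time interval. The density $\rho$ is bounded below by a positive constant, and for some constant Maxwellian $M_\infty$,
\[
\sup_{t,x}\,\jap x^2\,|\partial^\alpha(f-M_\infty)|_p<\infty\qquad\text{for all }\alpha\text{ and }p.
\]
Initial data are \emph{admissible} if they are nonnegative and satisfy the same bounds.
\end{defn}

\begin{prop}[Well-posedness and continuation]\label{p:local}
Admissible data give a unique maximal classical solution. It can be continued as long as $\inf_x\rho$ stays away from zero and $\sup_x[f]_2$ stays bounded. If the solution exists on a compact interval, then so do the solutions with nearby data, and the seminorms $\sup_{t,x}|\partial^\alpha(\cdot)|_p$ of the difference tend to zero as the data converge in the seminorms of Definition~\ref{d:solution}.
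\end{prop}

\begin{proof}
\textsc{Step 1.} Suppose that $\nu[g]\ge\rho_0\nu-A$ with $\rho_0>0$, and that $\T h+\nu[g]h=F$, where
\[
|F|\le\big(\tfrac12\rho_0\nu+A'\big)|\tilde h|_p\,m_p+|S| .
\]
Let $\Lambda=A+2A'+1$ and $\|h\|_*=\sup_{t,x}e^{-\Lambda t}|h|_p$. Comparing with multiples of $e^{\Lambda t}m_p$ along characteristics, we get
\begin{equation}\label{e:barrier}
\|h\|_*\le\sup_x|h(0)|_p+\tfrac12\|\tilde h\|_*+\|S\|_* .
\end{equation}

\textsc{Step 2.} Let $f^0=\fin$ and $\T f^{n+1}+\nu[f^n]f^{n+1}=Q^+(f^n,f^n)$, with $f^{n+1}(0)=\fin$. The iterates are nonnegative. Choose $\rho_0>0$ and $A$ so that $\int\fin\ge2\rho_0$ and $[\fin]_1+[\fin]_2\le A/2$. Suppose that the iterates up to $f^n$ satisfy
\begin{equation}\label{e:iter}
\int f^n\dd\xi\ge\rho_0,\qquad[f^n]_1+[f^n]_2\le A .
\end{equation}
Let $p\ge\max(p_0,4C_0A/\rho_0)$. By Lemma~\ref{l:gain} and \eqref{e:nu}, \textsc{Step} 1 applies with $h=f^{n+1}$, $\tilde h=f^n$ and $S=0$. By induction, $\|f^{n+1}\|_*\le2\sup|\fin|_p$ for every such $p$. Using this bound for $p+1$, we get $|\T f^{n+1}|_p\lesssim1$. Since $\nabla_x\fin$ is bounded in $|\cdot|_{p+1}$, it follows that $|f^{n+1}(t)-\fin|_p\lesssim t$. So \eqref{e:iter} holds for all $n$ on a time interval that depends on $\rho_0$ and on finitely many seminorms of $\fin$.

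\textsc{Step 3.} Each of the sequences $h^n=f^n-f^{n-1}$, $h^n=f^n-M_\infty$ and $h^n=\partial^\alpha f^n$ solves
\begin{equation}\label{e:linear}
\T h^{n+1}+\nu[f^n]h^{n+1}=Q^+(h^n,f_1)+Q^+(f_2,h^n)-f_3\,\nu[h^n]+S .
\end{equation}
Here $f_1,f_2,f_3$ are iterates or $M_\infty$. The source $S$ vanishes in the first two cases, and it is bilinear in derivatives of lower order in the third. We apply Lemma~\ref{l:gain} with the exponent $p$ on $h^n$ and $p+1$ on $f_1$ and $f_2$. The first three terms on the right are bounded by $(\frac12\rho_0\nu+A')|h^n|_pm_p$.

Now \eqref{e:barrier} shows that $f^n$ converges and, by induction on $|\alpha|$, that all derivatives are bounded in every $|\cdot|_p$. Multiplying \eqref{e:linear} by $\jap x$, and then by $\jap x^2$, only adds to $S$ a term that has already been estimated with the exponent $p+1$. The limit is a classical solution.

\textsc{Step 4.} The same estimates apply to a classical solution, with $\tilde h=h$ in \eqref{e:barrier}. They bound all its seminorms on any finite interval where \eqref{e:iter} holds for some $\rho_0$ and $A$. This proves the continuation criterion. The difference of two solutions satisfies \eqref{e:linear} with $S=0$, so it is bounded by its initial value. This gives uniqueness. It also shows that \eqref{e:iter} persists for nearby data, with $\rho_0/2$ and $2A$. The convergence of derivatives follows by interpolation.
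\end{proof}

We call $f$ \emph{symmetric} if $f(t,Ox,i,Ov,I)=f(t,x,i,v,I)$ for all $O\in O(3)$. By uniqueness, symmetric data give symmetric solutions.

\section{Imploding solutions of the Euler equations}\label{s:euler}

\subsection{The profiles}

From now on, the singular time is $t=0$, and we write $\tau=-t$. In terms of the sound speed $c$, the isentropic Euler equations with adiabatic exponent $1+2/\ell$ are
\begin{equation}\label{e:euler}
\partial_tc+u\cdot\nabla c+\frac c\ell\operatorname{div}u=0,\qquad\partial_tu+u\cdot\nabla u+\ell c\nabla c=0 .
\end{equation}
We identify a radial vector field with its radial component, and a prime denotes a radial derivative.

\begin{thm}[Smooth profiles -- \cite{MRRS1}, see also {\cite[Section 2]{MRRS2}}]\label{t:profile}
There is a set $\Sigma\subset(3,\infty)$, with no accumulation point in $(3,\infty)$, for which the following holds. For $\ell\in(3,\infty)\setminus\Sigma$, there are numbers $r$ below and arbitrarily close to
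\[
r_+=1+\frac2{(1+\sqrt\ell)^2},
\]
and for each of them a radial function $\cc>0$ and a radial vector field $\uu$, both in $C^\infty(\R^3)$, such that
\begin{enumerate}
\item $(c,u)=\tau^{1/r-1}(\cc,\uu)(x/\tau^{1/r})$ solves \eqref{e:euler};
\item $\cc\approx\jap y^{1-r}$, and $|\nabla^j(\cc,\uu)|\lesssim\jap y^{1-r-j}$ for every $j\ge0$;
\item with $b=y/r+\uu$, there is $y_*>0$ such that $b>\cc$ for $|y|>y_*$, and $b'>|\cc'|$ for $|y|\le y_*$.
\end{enumerate}
\end{thm}

In the notation of these papers, and up to a normalization of the radial variable $Z$, we have $b=Z(1-w)/r$, $\cc=Z\sigma/r$ and $y_*=Z_2$. The last inequality is their repulsivity property inside the light cone.

The inequality in \eqref{e:threshold} is equivalent to $(\ell+\gamma-1)(r_+-1)>1$. We can therefore fix a profile for which
\begin{equation}\label{e:beta}
\beta:=(\ell+\gamma-1)(r-1)-1\in(0,1).
\end{equation}
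We also fix $y_1>y_*$ so that $b'>|\cc'|$ on the closure of the ball $B=\{|y|<y_1\}$.

\subsection{Fluid variables}

We parametrize all Maxwellians by $U=(\ell c,u,\zeta)\in(0,\infty)\times\R^3\times\R^N$, where
\[
\rho_i=\mu_ic^\ell e^{\zeta_i/c},\qquad\rho\theta=\frac\ell{\ell+2}c^{\ell+2}.
\]
We write $M[U]$ for the Maxwellian, $M_U$ for its derivative in $U$, and $\phi_U=M_U/M$. The components of $\phi_U$ are collision invariants. We define the matrices $\B(U)$, $\A_l(U)$ and the positive quadratic form $\A_0(U)$ by
\[
\B=\int\varphi\otimes M_U\dd\xi,\qquad\B\A_l=\int v_l\,\varphi\otimes M_U\dd\xi,\qquad\A_0=\int\phi_U\otimes\phi_U\,M\dd\xi .
\]
Since $\phi_U=\A_0\B^{-1}\varphi$, we also have $\A_0\A_l=\int v_l\,\phi_U\otimes\phi_UM\dd\xi$.

The Euler system of the mixture is $\partial_tU+\A_l(U)\partial_lU=0$, and $\A_l$ is homogeneous of degree one. This system transports the ratios $\rho_i/\rho$. The pressure $\rho\theta$ has material derivative $-(1+2\rho/\sum\ell_i\rho_i)\rho\theta\operatorname{div}u$. Hence, for $V=(V_0,V_u,V_\zeta)$,
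\begin{equation}\label{e:isentropic}
\A_l=u_l+cJ_l\quad\text{and}\quad\A_0=c^{\ell-2}H\qquad\text{when }\zeta=0,
\end{equation}
where $J_lV=((V_u)_l,V_0e_l,0)$ and
\[
H(V)=\Big(1+\frac2\ell\Big)(V_0^2+|V_u|^2)+\sum_i\mu_iV_{\zeta_i}^2+\frac\ell2\Big(\sum_i\mu_iV_{\zeta_i}\Big)^2 .
\]
To get the formula for $\A_0$, we insert the differentials of $\rho_i$ and $\theta$ at $\zeta=0$ in
\[
\A_0=\sum_i\rho_i\Big((\mathrm d\log\rho_i)^2+\frac{|\mathrm du|^2}\theta+\frac{\ell_i}2(\mathrm d\log\theta)^2\Big).
\]
The matrices $J_l$ are symmetric for $H$, and $n_lJ_l$ has norm $|n|$. We extend $H$ to tensors by summing over their indices. Solutions of \eqref{e:euler} give solutions of the mixture system with $\zeta=0$. We write $\mathsf U=(\ell\cc,\uu,0)$.

\subsection{The linearized flow}

A function $X$ with values in $\R\times\R^3\times\R^N$ is \emph{symmetric} if its scalar components are radial and its vector component is a radial field.

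\begin{lemma}[Repulsivity]\label{l:repulsivity}
There is $c_0>0$, independent of $n$, for which the following holds. If $X$ is smooth and symmetric, $n\ge1$ and $Z=\nabla^{n-1}X$, then at every point of $B$,
\[
H\big((\partial_mb_l+\partial_m\cc\,J_l)\,\partial_lZ,\partial_mZ\big)\ge c_0H(\nabla^nX)-C_nH(\nabla^{n-1}X).
\]
\end{lemma}

\begin{proof}
At the origin, $\nabla b=b'(0)\,\mathrm{Id}$ with $b'(0)>0$, and $\nabla\cc=0$. So the inequality holds in a ball $|y|\le y_0$ independent of $n$. The tensor field $Z$ is equivariant under rotations, so its tangential derivatives are bounded by $C_n|Z|/|y|$. For $|y|\ge y_0$, the left hand side is therefore at least $(b'-|\cc'|)H(Z')-C_n|Z||\nabla Z|$, and $H(\nabla Z)\le H(Z')+C_n|Z|^2$.
\end{proof}

The Euler system linearized at the profile, in self-similar variables, is $\partial_sX=\mathcal LX$, with
\[
\mathcal LX=-(b_l+\cc J_l)\partial_lX-\Big(1-\frac1r\Big)X-\big(\mathrm D\A_l(\mathsf U)X\big)\partial_l\mathsf U .
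\]
Let $\mathcal H^n$ be the space of symmetric functions in $H^n(B)$.

\begin{prop}[Dichotomy]\label{p:dichotomy}
For $n$ large, $\mathcal L$ generates a strongly continuous semigroup on $\mathcal H^n$, with no boundary condition. For all but finitely many $\sigma\in(0,1)$, there is a projection $\Pi$ of finite rank, commuting with the semigroup, and a number $\omega_0>0$ such that
\[
\|e^{s(\mathcal L+\sigma/r)}(1-\Pi)\|\lesssim e^{-\omega_0s},\qquad\big((\mathcal L+\sigma/r)z,z\big)\ge\omega_0|z|^2\quad\text{for }z\in\operatorname{Ran}\Pi .
\]
Here $(\cdot,\cdot)$ is a suitable scalar product on $\operatorname{Ran}\Pi$.
\end{prop}

\begin{proof}
We extend the coefficients and the data to $\R^3$, solve the resulting symmetric hyperbolic system, and restrict to $B$. Since $b>\cc$ on $\partial B$, the boundary term in the energy identity on $B$ has a good sign. So the restriction depends only on the data in $B$. This defines the semigroup, and $\|e^{s\mathcal L}X\|_{L^2}\lesssim e^{Cs}\|X\|_{L^2}$.

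We differentiate the equation $n$ times and apply Lemma~\ref{l:repulsivity}. With $C$ independent of $n$,
\[
\frac{\mathrm d}{\mathrm ds}\int_BH(\nabla^nX)\le-(2nc_0-C)\int_BH(\nabla^nX)+C_n\|X\|^2_{H^{n-1}}.
\]
For $n$ large, interpolation gives
\[
\|e^{s\mathcal L}X\|_{H^n}\le C_ne^{-2s}\|X\|_{H^n}+C_ne^{Cs}\|X\|_{L^2}.
\]
The embedding of $H^n(B)$ in $L^2(B)$ is compact. On a subspace of finite codimension, depending on $s$, the last term is thus smaller than the previous one. Hence the essential growth bound of the semigroup is at most $-2$.

By \cite[Theorem V.3.1]{EN}, the spectrum of $\mathcal L$ in $\{\operatorname{Re}\geq-1\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup is $O(e^{-s})$ on the complementary invariant subspace. We take any $\sigma$ such that no eigenvalue has real part $-\sigma/r$, and we let $\Pi$ be the spectral projection for the eigenvalues with larger real part.
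\end{proof}

\section{The change of variables and the weights}\label{s:cov}

A function $f/\eps$ solves \eqref{e:boltzmann} if and only if
\begin{equation}\label{e:eps}
\T f=\eps^{-1}Q(f,f).
\end{equation}
We work with \eqref{e:eps} for $t\in[t_0,0)$, where $t_0=-\eps$. The parameters are chosen in the order $q$, $k$, $\sigma$, $A$, $K$, $\eps$. The integer $k\ge10$ is the number of derivatives. It is large enough for Proposition~\ref{p:dichotomy} to hold with $n=k-1$, and $\sigma\in(0,\beta/2)$ is one of the values allowed there. The constants $A$ and $K$ are chosen in Section~\ref{s:energy}.

\subsection{The approximate solution}

Let $y=x/\tau^{1/r}$. Let $\chi$ be a smooth radial cut-off function, with $0\le\chi\le1$, equal to one for $|x|\le1$ and to zero for $|x|\geq2$. We set
\[
\bar U=(\ell\bar c,\bar u,0)=\chi\,\tau^{1/r-1}\mathsf U(y)+(1-\chi)(\ell,0,0).
\]
The error $\mathcal C=\partial_t\bar U+\A_l(\bar U)\partial_l\bar U$ is supported in $\mathbb A=\{1\le|x|\le2\}$. All its derivatives in $x$ are bounded uniformly in $t$.

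Given a symmetric classical solution of \eqref{e:eps}, we write
\[
f=M+G,\qquad M=M[U],\qquad U=\bar U+\tilde U,
\]
where $G$ is microscopic. Then $\tilde U$ is symmetric, and
\begin{gather}
\T G=\eps^{-1}\mathcal Q-M_U\T U,\qquad\mathcal Q:=L_MG+Q(G,G),\label{e:G}\\
\partial_tU+\A_l(U)\partial_lU=\mathcal R:=-\B^{-1}\int v_l\,\varphi\,\partial_lG\dd\xi .\label{e:U}
\end{gather}
Subtracting the equation of $\bar U$,
\begin{equation}\label{e:Utilde}
\partial_t\tilde U+\A_l(U)\partial_l\tilde U=\mathcal R-\mathcal C-\big(\A_l(U)-\A_l(\bar U)\big)\partial_l\bar U .
\end{equation}

\subsection{Local units}

We define a length scale $R(t,x)=\chi_1(\tau^{1/r}\chi_2(|y|))$. Here $\chi_1$ and $\chi_2$ are smooth and nondecreasing. We take $\chi_2=1$ on $[0,y_1]$ and $\chi_2(a)=a$ for $a$ large. We take $\chi_1(a)=a$ for $a\le1$ and $\chi_1=2$ for $a\ge3$. Then
\[
R\approx\min(1,|x|+\tau^{1/r}),\qquad R=\tau^{1/r}\quad\text{when }y\in B .
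\]
The velocity scale and the local Knudsen number are
\[
\lambda=R^{1-r},\qquad\kappa=\eps R^\beta .
\]
Note that $\kappa\lesssim\eps$ everywhere. This is where \eqref{e:threshold} is used.

To use \emph{local units} at a point $(t,x)$ means to freeze the values of $R$ and $\lambda$ at that point, and then to measure lengths in units of $R$, times in units of $R^r$, the variables $v$ and $U$ in units of $\lambda$, the variable $I$ in units of $\lambda^2$, and $f$ in units of $\lambda^{\ell-\ell_i}$. This change of variables preserves the formula for $M[U]$. It turns \eqref{e:eps} into the same equation with $\kappa$ in place of $\eps$, because $R^r\lambda^{\ell+\gamma}=R^{-\beta}$.

In local units, $\bar c\approx1$, and $\bar U$, its derivatives and the derivatives of $\log R$ are bounded, uniformly in $(t,x)$. We fix a compact family $\mathcal K$ that contains $M[U]$ for all $U$ within a fixed small distance of these values of $\bar U$. We then take $q$ from Lemma~\ref{l:coercivity}.

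\subsection{The weights}

\begin{lemma}[A time function]\label{l:time}
There is a bounded smooth function $\Psi(t,x)$, whose derivatives are bounded in local units, such that for $\eps$ small,
\[
\partial_t\Psi+\bar u\cdot\nabla\Psi-\bar c\,|\nabla\Psi|\gtrsim R^{-r}\one_{y\notin B}.
\]
\end{lemma}

\begin{proof}
Let $\Psi=t+\Psi_0(|y|)$. Here $\Psi_0=0$ on $[0,y_*]$, $\Psi_0'>0$ on $(y_*,\infty)$, and $\Psi_0(a)=1-a^{-r}$ for $a$ large. For $|x|\le1$, the left hand side equals $1+\tau^{-1}\Psi_0'\,(b-\cc)$. It is nonnegative, and it is $\gtrsim\tau^{-1}|y|^{-r}\approx R^{-r}$ when $|y|\ge y_1$. For $|x|\ge1$, we have $\Psi=t+1-\tau|x|^{-r}$, and the left hand side is at least $1-C\tau$.
\end{proof}

For $0\le j\le k$, we define
\[
W=e^{-K\Psi}R^{-3-2\sigma},\qquad w_j=R^{2j}W,\qquad q_j=q+\frac{2(k-j)}{r-1},\qquad\eta=\eps^2W\lambda^{-(2\ell+q_0+\gamma)}.
\]
The power of $R$ in $\eta$ exceeds $2\beta$. Therefore
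\begin{equation}\label{e:eta}
\eta\lesssim\kappa^2,\qquad|\log\eta|\lesssim|\log\kappa| .
\end{equation}
Let $\MM_p(t,x,\xi)=M+\eta\lambda^{\ell-\ell_i}m_p(i,v/\lambda,I/\lambda^2)$. In local units, this is the weight of Section~\ref{s:prelim}. The derivatives of order $j$ will be integrated against
\[
\Omega_j=\frac{w_j}{\lambda^\ell\,\MM_{q_j}} .
\]
The exponents $q_j$ and the amplitude $\eta$ were chosen so that all powers of $R$ cancel in the tail:
\begin{equation}\label{e:Omega}
\frac1{\Omega_j}=\frac{\lambda^\ell M}{w_j}+\eps^2(\lambda^2+|v|^2)^{-\gamma/2}(\lambda^2+e)^{-(q_j+\ell_i)/2}.
\end{equation}

At each point $(t,x)$, we define \emph{in local units}
\[
a_j^2=H(\nabla^j\tilde U),\qquad g_j=\|\nabla^jG\|_{q_j},\qquad\tilde g_j=\|\nabla^jG\|_{q_j,\nu},\qquad h=\|G\|_{q_3,\nu}+\|\nabla G\|_{q_3,\nu}.
\]
We write $a^2=\sum_{j\le k}a_j^2$ and $a_{<j}^2=\sum_{n<j}a_n^2$, and likewise for $g$ and $\tilde g$. Note that $g\le\tilde g$ and $h\lesssim\tilde g$. The size of the perturbation and its dissipation are
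\[
\mathcal N(t)=\int_{\R^3}(a^2+g^2)\,W\dd x,\qquad\mathcal D(t)=\int_{\R^3}(a^2+\kappa^{-1}\tilde g^2)\,R^{-r}W\dd x .
\]

\begin{lemma}[Pointwise bounds]\label{l:pointwise}
Assume that $\mathcal N(t)\le\eps^{2/3}$ and $\eps$ is small. Then, in local units, $M\in\mathcal K$ and
\begin{align}
a_j+\|\nabla^jG\|_{q_{j+2}-1,\nu}&\le\eps^{1/4}R^{\sigma/2}&&\text{for }j\le k-2,\label{e:sup}\\
|\nabla^j\mathcal R|&\lesssim g+\eps^{1/4}a&&\text{for }j\le k-1.\label{e:R}
\end{align}
Moreover,
\begin{equation}\label{e:cubic}
\int\kappa^{-1}a^2h^2R^{-r}W\dd x\le\eps^{1/2}\mathcal D .
\end{equation}
\end{lemma}

\begin{proof}
On a ball centered at $x$ whose radius is a small multiple of $R$, the functions $R$, $W$, $\kappa$ are comparable to their values at $x$. The embedding $H^2\subset L^\infty$ on this ball gives $a_j\lesssim R^\sigma\mathcal N^{1/2}$ for $j\le k-2$. So $M\in\mathcal K$, and $U$ is bounded in $C^2$ in local units.

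By \eqref{e:elementary} and \eqref{e:eta}, we then have $|\nabla^n\MM_p|\lesssim|\log\kappa|^n\MM_p$ for $n\le2$. We apply the same embedding to the $L^2(\dd\xi)$-valued function $\MM_{q_{j+2}}^{-1/2}\nabla^jG$. Since the $q_n$ decrease with $n$, we get
\[
\|\nabla^jG\|_{q_{j+2}}\lesssim|\log\kappa|^2R^\sigma\mathcal N^{1/2}.
\]
The second inequality in \eqref{e:elementary}, together with $|\log\kappa|^3R^{\sigma/2}\lesssim|\log\eps|^3$, gives \eqref{e:sup}.

In a product of derivatives of total order at most $k$, at most one factor has order larger than $k-2$. Thus \eqref{e:R} follows from \eqref{e:U} and \eqref{e:sup}.

Finally, the same embedding with the extra weight $\nu$ gives
\[
\kappa^{-1}R^{-r}h^2\lesssim|\log\kappa|^4R^{2\sigma}\mathcal D\lesssim|\log\eps|^4\mathcal D
\]
at every point. We multiply by $a^2W$ and integrate to obtain \eqref{e:cubic}.
\end{proof}

\section{The energy estimate}\label{s:energy}

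Let $s=-\log\tau$ and $s_0=-\log\eps$. We define the rescaled fluid perturbation on the ball $B$ by
\[
X(s,y)=\tau^{1-\frac1r-\frac\sigma r}\,\tilde U(t,\tau^{1/r}y).
\]
The following estimate controls the full perturbation by a norm of $X$ with one derivative less.

\begin{prop}[Energy estimate]\label{p:energy}
We can choose $k$ and $K$ so that the following holds for $\eps$ small. If a symmetric classical solution of \eqref{e:eps} satisfies $\mathcal N\le\eps^{2/3}$ on $[t_0,t]$, then
\[
\mathcal N(t)+\int_{t_0}^t\mathcal D\dd t'\lesssim\mathcal N(t_0)+\eps+\int_{s_0}^s\|X\|_{\mathcal H^{k-1}}^2\dd s' .
\]
\end{prop}

\begin{proof}
For $|\alpha|=j\le k$, let
\[
V_\alpha=\partial^\alpha\tilde U,\qquad Y_\alpha=M_UV_\alpha+\partial^\alpha G,\qquad\mathcal E_j=\sum_{|\alpha|=j}\iint\Omega_jY_\alpha^2\dd\xi\dd x .
\]
Note that $\partial^\alpha G$ is microscopic. In local units, it follows from \eqref{e:elementary} that
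\[
\|Y_\alpha\|_{q_j}^2=\big(1+O(\sqrt\eta)\big)\big(\A_0(V_\alpha)+\|\partial^\alpha G\|_{q_j}^2\big).
\]
Hence $\sum_j\mathcal E_j\approx\mathcal N$. By \eqref{e:G}, $\T Y_\alpha=\eps^{-1}\partial^\alpha\mathcal Q+S_\alpha$, where
\begin{align}
S_\alpha&=(\T M_U)V_\alpha+M_U\T V_\alpha-\partial^\alpha(M_U\T U)\label{e:S1}\\
&=(\T M_U)V_\alpha-[\partial^\alpha,M_U]\T\tilde U-\partial^\alpha(M_U\T\bar U).\label{e:S2}
\end{align}
The derivatives of order $j+1$ have cancelled in \eqref{e:S2}. The decay in Definition~\ref{d:solution} allows us to integrate by parts, and we obtain
\[
\frac{\mathrm d\mathcal E_j}{\mathrm dt}=\int(T_1+T_2+T_3)\,R^{-r}W\dd x,
\]
where, in local units, with $\MM=\MM_{q_j}$ and with sums over $|\alpha|=j$,
\[
T_1=\sum\int(\T\log\Omega_j)\frac{Y_\alpha^2}\MM\dd\xi,\qquad
T_2=2\sum\int\frac{S_\alpha Y_\alpha}\MM\dd\xi,\qquad
T_3=\frac2\kappa\sum\int\frac{\partial^\alpha\mathcal Q\;Y_\alpha}\MM\dd\xi .
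\]

We estimate these terms at a fixed point, in local units. We call a term \emph{negligible} if, for every $\vartheta>0$ and all $\eps$ small enough in terms of $\vartheta$ and the other parameters, it is bounded by
\begin{equation}\label{e:negligible}
\vartheta\,(a^2+\kappa^{-1}\tilde g^2)+C_\vartheta\big(\kappa\one_{|x|\le2}+\one_{\mathbb A}+\kappa^{-1}a^2h^2\big).
\end{equation}
For example, $\eps^{1/4}a^2$, $|\log\kappa|^2(a+\tilde g)\tilde g$, $\one_{|x|\le2}(\kappa a+g)$ and $\one_{\mathbb A}a$ are negligible, with any constant in front. We write $\mathfrak n$ for negligible terms. In \textsc{Steps} 1 to 4, a plain $O(\cdot)$ has a constant independent of $j$, $k$, $\sigma$ and $K$. The constants in $O_k(\cdot)$, $c_k$ and $C_k$ do not depend on $K$.

\medskip
\textsc{Step 1: the weight.} Let $\mathsf A$ and $\mathsf B$ be the two terms on the right of \eqref{e:Omega}. Then
\[
\T\log\Omega_j=-\frac M\MM\,\T\log\mathsf A-\frac{\eta m_{q_j}}\MM\,\T\log\mathsf B .
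\]
The first derivatives of $U$ in $t$ and $x$ are $O(1)$, by \eqref{e:U} and \eqref{e:sup}. So
\[
-\T\log\mathsf A=\T\log w_j+O(\jap\xi^3),\qquad|\T\log w_j|\lesssim\jap v .
\]
The term $\mathsf B$ depends on $(t,x)$ only through $\lambda$, so that $|\T\log\mathsf B|\lesssim|\T\lambda|\jap v^{-2}\lesssim1$. By \eqref{e:elementary}, we conclude that
\[
|\T\log\Omega_j|\lesssim|\log\kappa|^{3/2}\qquad\text{uniformly in }\xi .
\]
Thus, all the terms of $T_1$ that contain $\partial^\alpha G$ are negligible. In the remaining term, we can replace $M/\MM$ by $1$ and drop the part with $\mathsf B$. By \eqref{e:elementary}, the error is $\lesssim\sqrt\eta\,a^2$. We are left with
\begin{equation}\label{e:T1}
T_1=\sum\A_0\big((\partial_t\log w_j+\partial_l\log w_j\,\A_l)V_\alpha,V_\alpha\big)+O(a_j^2)+\mathfrak n .
\end{equation}

\medskip
\textsc{Step 2: the source.} In \eqref{e:S2}, we replace $\partial_t\tilde U$ using \eqref{e:Utilde}. By Lemma~\ref{l:pointwise},
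\[
|S_\alpha|\lesssim(a+g+\one_{|x|\le2})\jap\xi^{2k+3}M .
\]
We write
\begin{equation}\label{e:split}
\frac{Y_\alpha}\MM=\phi_U\cdot V_\alpha+\frac{\partial^\alpha G-\eta m_{q_j}\phi_U\cdot V_\alpha}\MM,\qquad\|\eta m_{q_j}\phi_U\cdot V_\alpha\|_{q_j,\nu}\lesssim\sqrt\eta\,a_j\lesssim\kappa a_j .
\end{equation}
The contribution of the fraction on the right to $T_2$ is negligible. Since $\phi_U=\A_0\B^{-1}\varphi$,
\[
T_2=2\sum\A_0\Big(\B^{-1}\int\varphi S_\alpha\dd\xi,V_\alpha\Big)+\mathfrak n .
\]
We compute this moment from \eqref{e:S1}. We have
\[
\int\varphi M_U\T V_\alpha\dd\xi=\B(\partial_tV_\alpha+\A_l\partial_lV_\alpha),\qquad\int\varphi M_U\T U\dd\xi=\B\mathcal R .
\]
We apply $\partial^\alpha$ to \eqref{e:Utilde} and substitute. The term $\partial^\alpha\mathcal R$ cancels, and
\begin{multline*}
\B^{-1}\int\varphi S_\alpha\dd\xi=\B^{-1}\int\varphi\,(\T M_U)V_\alpha\dd\xi-\partial^\alpha\big((\A_l(U)-\A_l(\bar U))\partial_l\bar U\big)\\
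-[\partial^\alpha,\A_l(U)]\partial_l\tilde U-\B^{-1}[\partial^\alpha,\B]\mathcal R-\partial^\alpha\mathcal C .
\end{multline*}
The last two terms give negligible contributions, by \eqref{e:sup} and \eqref{e:R}. The first two are $O(|V_\alpha|)+O_k(a_{<j}+\eps^{1/4}a)$. In the commutator with $\A_l$, the only terms that are not $O_k(a_{<j}+\eps^{1/4}a)$ are the $j$ terms in which exactly one derivative falls on $\A_l$. With $Z=\nabla^{j-1}\tilde U$, we obtain
\begin{equation}\label{e:T2}
T_2=-2j\,\A_0\big(\partial_m[\A_l(\bar U)]\,\partial_lZ,\partial_mZ\big)+O(a_j^2)+O_k(a_{<j}a_j)+\mathfrak n .
\end{equation}
The first term is absent when $j=0$.

\medskip
\textsc{Step 3: the collisions.} The function $\partial^\alpha\mathcal Q$ is microscopic, so the first term in \eqref{e:split} does not contribute to $T_3$. We write $\partial^\alpha\mathcal Q=L_M\partial^\alpha G+\mathcal Q_\alpha$. We claim that for any $G_3$,
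\begin{equation}\label{e:Qalpha}
\Big|\int\frac{\mathcal Q_\alpha G_3}\MM\dd\xi\Big|\le C_k\big(\tilde g_{<j}+\eps^{1/4}\tilde g+ah\big)\|G_3\|_{q_j,\nu}.
\end{equation}
By the Leibniz rule, $\mathcal Q_\alpha$ consists of two kinds of terms. We apply Lemma~\ref{l:bilinear} with $p=q_j$ to each of them.

The first kind pairs $\nabla^nM$ with $\nabla^{j-n}G$, for $n\ge1$. If $n\le k-2$, the norm of $\nabla^nM$ is bounded, and we get $\tilde g_{<j}$. If $n\ge k-1$, this norm is $\lesssim1+a$. In that case $j-n\le1$ and $q_j\le q_3$, so we get $\tilde g_{<j}+ah$.

The second kind pairs $\nabla^nG$ with $\nabla^{j-n}G$. If both orders are at most $k-2$, we take $p'=q-1$ and bound the factors in the weaker norm by \eqref{e:sup}. Otherwise, one order is at most $1$ and $j\geq k-1$, so that $q_j\le q_3-1$. We then take $p'=p$ and apply \eqref{e:sup} to the factor of low order. In both cases we get $\eps^{1/4}\tilde g$. This proves \eqref{e:Qalpha}.

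We combine \eqref{e:Qalpha} with Lemma~\ref{l:coercivity}. The correction in \eqref{e:split} contributes $\lesssim(\tilde g+ah)a$, which is negligible. Therefore
\begin{equation}\label{e:T3}
T_3\le-c_k\kappa^{-1}\tilde g_j^2+C_k\kappa^{-1}\tilde g_{<j}^2+\mathfrak n .
\end{equation}

\medskip
\textsc{Step 4: the fluid terms.} In \eqref{e:T1} and \eqref{e:T2}, we replace $U$ by $\bar U$ in $\A_0$ and $\A_l$, at a negligible cost, and we use \eqref{e:isentropic}. Recall that
\[
\log w_j=(2j-3-2\sigma)\log R-K\Psi .
\]
The contribution of $\Psi$ is at most $-K\bar c^{\,\ell-2}(\partial_t\Psi+\bar u\cdot\nabla\Psi-\bar c|\nabla\Psi|)a_j^2$. By Lemma~\ref{l:time}, for all $j\le k$,
\begin{equation}\label{e:outside}
T_1+T_2\le C_k(a_j^2+a_{<j}^2)-cK\one_{y\notin B}\,a_j^2+\mathfrak n .
\end{equation}
When $y\in B$, we have $\nabla R=0$, $\partial_t\log R=-1/r$ and $\bar U=\mathsf U$ in local units. The terms proportional to $j$ in \eqref{e:T1} and \eqref{e:T2} add up to
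\[
-2j\,\cc^{\ell-2}H\big((\partial_mb_l+\partial_m\cc\,J_l)\partial_lZ,\partial_mZ\big).
\]
By Lemma~\ref{l:repulsivity}, for $j=k$ this is at most $-cka_k^2+C_ka_{<k}^2$, with $c$ independent of $k$. We now fix $k$ so large that this absorbs the terms $O(a_k^2)$. We get
\begin{equation}\label{e:inside}
T_1+T_2\le-a_k^2+C_ka_{<k}^2+\mathfrak n\qquad\text{for }j=k\text{ and }y\in B .
\end{equation}

\medskip
\textsc{Step 5: summation.} Let $\mathcal E=\sum_jA^{-j}\mathcal E_j\approx\mathcal N$. We choose $A$ large, so that the sum of the inequalities \eqref{e:T3} is at most $-c\kappa^{-1}\tilde g^2+\mathfrak n$. Then we choose $K$ large, so that the sum of the inequalities \eqref{e:outside} is at most $-a^2+\mathfrak n$ for $y\notin B$. For $y\in B$, we use \eqref{e:inside} when $j=k$ and \eqref{e:outside} when $j<k$. The sum is at most $-ca^2+Ca_{<k}^2+\mathfrak n$. Finally, we take $\vartheta$ small in \eqref{e:negligible}, and then $\eps$ small. Using \eqref{e:cubic},
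\[
\frac{\mathrm d\mathcal E}{\mathrm dt}+c\mathcal D\lesssim\int_{y\in B}a_{<k}^2R^{-r}W\dd x+\int\big(\kappa\one_{|x|\le2}+\one_{\mathbb A}\big)R^{-r}W\dd x .
\]
The first integral is $\approx\tau^{-1}\|X\|_{\mathcal H^{k-1}}^2$. The second one is $\lesssim\eps\,\tau^{(\beta-2\sigma)/r-1}+1$. Since $2\sigma<\beta$ and $t_0=-\eps$, its integral in time is $\lesssim\eps$. We integrate, use $\mathrm ds=\mathrm dt/\tau$, and conclude the proof.
\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

\textsc{Step 1: the data.} Let $\Pi$ be the projection of Proposition~\ref{p:dichotomy} in $\mathcal H^{k-1}$. Restrictions of symmetric functions of $C_c^\infty(\R^3)$ are dense in $\mathcal H^{k-1}$, and $\Pi$ has finite rank. So there is a linear map $z\mapsto X_z$, from $\operatorname{Ran}\Pi$ to the symmetric functions of $C_c^\infty(\R^3)$, such that $\Pi(X_z|_B)=z$. For $|z|^2\le\eps$, we consider the solution of \eqref{e:eps} with data
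\[
f(t_0,x,\cdot)=M\Big[\bar U(t_0,x)+\eps^{\frac1r-1+\frac\sigma r}X_z(x/\eps^{1/r})\Big].
\]
For $\eps$ small, these data are symmetric and admissible, and they are constant for $|x|\ge2$. Moreover, $G(t_0)=0$, $\Pi X(s_0)=z$ and $\mathcal N(t_0)\lesssim\eps$.

\medskip
\textsc{Step 2: the bootstrap.} The error $\mathcal C$ vanishes for $y\in B$. By \eqref{e:Utilde},
\begin{equation}\label{e:X}
\partial_sX=(\mathcal L+\sigma/r)X+\mathcal F\qquad\text{in }B,
\end{equation}
where
\[
\mathcal F=\tau^{2-\frac1r-\frac\sigma r}\Big(\mathcal R-\big(\A_l(U)-\A_l(\bar U)\big)\partial_l\tilde U-\big(\A_l(U)-\A_l(\bar U)-\mathrm D\A_l(\bar U)\tilde U\big)\partial_l\bar U\Big).
\]
We define
\[
\Theta(s)=|\Pi X(s)|^2+\frac1{\omega_0}\int_{s_0}^s|\Pi\mathcal F|^2\dd s' .
\]
By \eqref{e:X} and Proposition~\ref{p:dichotomy},
\begin{equation}\label{e:Theta}
\Theta'\ge\omega_0|\Pi X|^2 .
\end{equation}

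Suppose that $\mathcal N\le\eps^{2/3}$ and $\Theta\le\eps$ on an interval $[t_0,t]$. By Lemma~\ref{l:pointwise}, the derivatives of $\mathcal F$ up to order $k-1$ are $\lesssim R^{-\sigma}(g+\eps^{1/4}a)$. Since $g^2\lesssim\eps\kappa^{-1}\tilde g^2$,
\begin{equation}\label{e:F}
\int_{s_0}^s\|\mathcal F\|_{\mathcal H^{k-1}}^2\dd s'\lesssim\eps^{1/2}\int_{t_0}^t\mathcal D\dd t' .
\end{equation}
We bound $\int|\Pi X|^2$ by \eqref{e:Theta}. For $(1-\Pi)X$, we use Duhamel's formula, Proposition~\ref{p:dichotomy} and Young's inequality. Together, they give
\[
\int_{s_0}^s\|X\|_{\mathcal H^{k-1}}^2\dd s'\lesssim\eps+\eps^{1/2}\int_{t_0}^t\mathcal D\dd t' .
\]
We insert this in Proposition~\ref{p:energy} and absorb the last term. Going back to \eqref{e:F}, we find for $\eps$ small
\begin{equation}\label{e:improved}
\mathcal N(t)+\int_{t_0}^t\mathcal D\dd t'\le C\eps<\eps^{2/3},\qquad\frac1{\omega_0}\int_{s_0}^s|\Pi\mathcal F|^2\dd s'\le\frac\eps2 .
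\end{equation}

While $\mathcal N\le\eps^{2/3}$, Lemma~\ref{l:pointwise} keeps the $\rho_i$ and $\theta$ bounded below, and $[f]_2$ bounded above, on any interval $[t_0,t]$ with $t<0$. By Proposition~\ref{p:local} and the continuity of $\mathcal N$, the solution exists and satisfies \eqref{e:improved} for as long as $t<0$ and $\Theta\le\eps$.

\medskip
\textsc{Step 3: the choice of $z$.} We claim that for some $z$ we have $\Theta<\eps$ at all times. Otherwise, every $z$ in the ball $\{|z|^2\le\eps\}$ has a first time $s(z)<\infty$ at which $\Theta=\eps$. By \eqref{e:improved}, $|\Pi X|^2\ge\eps/2$ at that time. Then $\Theta'(s(z))>0$ by \eqref{e:Theta}.

The solution extends slightly beyond $s(z)$ and depends continuously on $z$, by Proposition~\ref{p:local}. Since $\Theta$ is nondecreasing and crosses the level $\eps$ transversally, $s(z)$ is continuous. So is the map
\[
z\mapsto\sqrt\eps\,\frac{\Pi X(s(z))}{|\Pi X(s(z))|}.
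\]
When $|z|^2=\eps$, we have $s(z)=s_0$, and this map sends $z$ to itself. It is therefore a retraction of a finite dimensional ball onto its boundary, which contradicts Brouwer's theorem. (If $\Pi=0$, then $\Theta\equiv0$ and there is nothing to prove.)

\medskip
\textsc{Step 4: conclusion.} For this value of $z$, the solution exists on $[-\eps,0)$, and $\mathcal N\le\eps^{2/3}$ throughout. By \eqref{e:sup}, in the original variables,
\[
\frac{|U-\bar U|}\lambda+\frac1{\lambda^\ell}\int|G|\dd\xi\lesssim\eps^{1/4}R^{\sigma/2}.
\]
Let $x=\tau^{1/r}y$ with $y$ in a bounded set. Then $R\approx\tau^{1/r}\to0$ and $\lambda\approx\tau^{1/r-1}$. Hence $\tau^{1-1/r}U\to\mathsf U(y)$ and $\rho^{-1}\int|G|\dd\xi\to0$. The formulas for $\rho_i$ and $\theta$ in terms of $U$ give the limits in Theorem~\ref{t:main} for the solution $\eps^{-1}f(t-\eps,x,\xi)$ of \eqref{e:boltzmann}. Since $\cc(0)>0$ and $r>1$, its mass density and its temperature at $x=0$ tend to infinity as $t\to T=\eps$. The proof is complete. \qed

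\end{document}
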